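\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dlog}{dlog}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\Car}{\mathcal{C}}

\theoremstyle{definition}
\newtheorem{Proposition}{Proposition}[subsection]
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Definition}[Proposition]{Definition}
\newtheorem{Notation}[Proposition]{Notation}
\newtheorem{Corollary}[Proposition]{Corollary}
\newtheorem{Remark}[Proposition]{Remark}
\numberwithin{equation}{subsection}

\title{Transcendental diagonals and the degrees of their reductions modulo primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The diagonal of an algebraic power series in several variables is usually transcendental, but its reduction modulo a prime $p$ is algebraic. We prove that, for a transcendental diagonal, the degree of this reduction is at least a constant times $p$ for all large $p$. This establishes van der Poorten's conjecture that these degrees are unbounded, and the order of growth is optimal. The proof uses the Cartier operator to compare Puiseux expansions in characteristic $p$ with exponents of a Gauss--Manin connection in characteristic zero.
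\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Diagonals and their reductions modulo primes}

Let $R=\sum a_{m_1,\ldots,m_n}x_1^{m_1}\cdots x_n^{m_n}\in\Qb[[x_1,\ldots,x_n]]$ be algebraic over $\Qb(x_1,\ldots,x_n)$. The series
\begin{equation}\label{eq:diag}
\Delta(R)=\sum_{m}a_{m,\ldots,m}\,t^m
\end{equation}
is called a diagonal. By \cite{DL}, one obtains the same class of series if one allows only rational functions $R$. This class contains the generating series of all multiple binomial sums \cite{BLS}, for instance that of the Ap\'ery numbers. Diagonals are integrals over vanishing cycles, and hence satisfy Picard--Fuchs equations \cite{D3}, \cite{Ch1}.

Let $f$ be a diagonal. Let $\pp$ be a maximal ideal of the ring of all algebraic integers, $p$ its residue characteristic, and $k$ its residue field, which is an algebraic closure of $\mathbb{F}_p$. For $p$ large, $f$ has a reduction $\bar f\in k[[t]]$. Furstenberg \cite{Fu}, for $R$ rational, and Deligne \cite{D3}, in general, proved that $\bar f$ is algebraic over $k(t)$. We put
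\begin{equation}
d_\pp(f)=[k(t,\bar f):k(t)].
\end{equation}
If $f$ has rational coefficients, this is the degree of $f \bmod p$ over $\mathbb{F}_p(t)$. Deligne suggested that $d_\pp(f)$ is bounded by a fixed power of $p$. This was proved by Adamczewski and Bell \cite{AB}, and the exponent was improved by Adamczewski, Bostan and Caruso \cite{ABC}.

\subsection{The problem of lower bounds}

If $f$ is algebraic, the degrees $d_\pp(f)$ are bounded. Van der Poorten conjectured the converse \cite{vdP} (see also \cite{AB}, \cite{ABC}): \emph{if a diagonal is transcendental, the degrees of its reductions are not bounded independently of $p$.}

To our knowledge, this was known only for particular families, in which an equation for $\bar f$ can be written down and analysed. The basic example is $\sum\binom{2m}{m}^2t^m$, where the equation involves the Hasse invariant and the analysis goes back to Igusa \cite{Ig}. Woodcock and Sharif \cite{WS} treated the series $\sum\binom{2m}{m}^rt^m$ and deduced their transcendence. Their method relies on congruences of Lucas type, and was developed in \cite{AGS}, \cite{AB} and \cite{ABD}. Caruso, F\"urnsinn and Vargas-Montoya \cite{CFV} have studied the Galois groups of the reductions for several families, and have formulated conjectures on their dependence on $p$.

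The difficulty in general is that a bound on the degree of $\bar f$ gives no bound on the degree in $t$ of its minimal polynomial. For example, the series $\sum m!\,t^m$ and $\sum\operatorname{lcm}(1,\ldots,m)t^m$ are transcendental, and both reduce to polynomials modulo every prime.

\subsection{Relating Puiseux expansions modulo $p$ to exponents in characteristic zero}

We study $\bar f$ at all the places of the function field $k(t,\bar f)$. The differential equation of $f$ restricts the leading exponent of a Puiseux expansion of $\bar f$, but only modulo $p$; this kind of argument is classical in the theory of $p$-curvature \cite{K1}. It cannot exclude a pole of order close to $p$.

The Cartier operator removes this ambiguity. Its iterates turn any given term of the expansion into the leading term of a new function, with an exponent between $0$ and $1$. The new function is the diagonal of a differential form which lies in a space independent of $p$. It therefore satisfies a differential equation independent of $p$. If the ramification index is small compared with $p$, the resulting congruence between two rational numbers is an equality.

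We use this twice. The first application bounds the ramification of $\bar f$. In the second we also follow the order of the differential form along a singular fibre, and this bounds the poles of $\bar f$. We can then consider infinitely many primes together and return to characteristic zero.

\subsection{Summary of the paper}

In \S2 we review the Gauss--Manin connection and the Cartier operator. In \S3 we construct local differential equations for diagonals in characteristic zero. In \S4 we use them to bound the ramification and the poles of $\bar f$. In \S5 we deduce the two theorems below.

\medskip
\noindent\textbf{Theorem 1.} \emph{Let $f\in\Qb[[t]]$ be a diagonal.}

\emph{(i) If $f$ is transcendental over $\Qb(t)$, there is $c>0$ such that $d_\pp(f)\geqslant cp$ for all sufficiently large $p$ and all $\pp$ above $p$.}

\emph{(ii) If $f$ is algebraic over $\Qb(t)$, then $d_\pp(f)$ is equal to the degree of $f$ for all sufficiently large $p$.}
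\medskip

Part (i) proves van der Poorten's conjecture. Part (ii) is classical and is included to complete the dichotomy. The linear bound is optimal, and $c$ cannot be chosen independently of $f$ (Remark \ref{rem:optimal}).

Part (i) comes from a more precise statement. Let $G_\pp$ be the Galois group over $k(t)$ of the minimal polynomial of $\bar f$. Let $\kappa$ be the positive integer of Definition \ref{def:kappa}, which is read off from the exponents of finitely many differential equations.

\medskip
\noindent\textbf{Theorem 2.} \emph{Let $f$ be a transcendental diagonal. For all sufficiently large $p$, either $p$ divides the order of $G_\pp$, or some place of $k(t,\bar f)$ has ramification index at least $p/\kappa$ over $k(t)$. In particular, $G_\pp$ contains an element of order at least $p/\kappa$.}
\medskip

In \S5.3 we give two consequences, on sequences which are periodic modulo primes and on Lucas congruences.

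We do not know whether Theorem 1 holds for every series in $\mathbb{Z}[[t]]$ which has a positive radius of convergence and satisfies a linear differential equation over $\mathbb{Q}(t)$. By a conjecture of Christol \cite{Ch2}, all such series should be diagonals.

\section{Definitions and setting}

We fix notation (\S2.1), we review the relation between diagonals and de Rham cohomology (\S2.2), we choose a compactification (\S2.3), and we review the Cartier operator (\S2.4).

\subsection{Notation}

We view $\Qb$ inside $\mathbb{C}$. By \cite{DL}, we may write $f=\Delta(P/Q)$ with $P,Q\in\Qb[x_1,\ldots,x_n]$, $n\geqslant2$ and $Q(0)=1$. Let $\ell$ be a bound for the degrees of $P$ and $Q$ in each variable. We put
$$t=x_1\cdots x_n,\qquad \dlog x=\frac{dx_1}{x_1}\wedge\cdots\wedge\frac{dx_n}{x_n},\qquad \Omega=\frac PQ\dlog x.$$
Over any field $F$, formula (\ref{eq:diag}) defines an $F((t))$-linear map $\Delta:F[[x_1,\ldots,x_n]][1/t]\to F((t))$. We extend it to forms by $\Delta(R\dlog x)=\Delta(R)\,dt/t$.

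A bar denotes reduction modulo $\pp$. The words ``for $p$ large'' mean: for all $\pp$ whose residue characteristic exceeds a bound depending only on the choices made in characteristic zero.

\begin{Notation}
For a point $s$ of the projective line, let $u_s=t-s$ if $s\neq\infty$, let $u_\infty=1/t$, and let $\theta_s=u_s\,d/du_s$. For a function or a series $w$, we define $w^{[s]}$ by
$$w\,\frac{dt}{t}=w^{[s]}\,\frac{du_s}{u_s}.$$
Thus $w^{[s]}=wu_s/t$ if $s\neq\infty$, and $w^{[\infty]}=-w$.
\end{Notation}

\subsection{Review on diagonals and the Gauss--Manin connection}

Let
$$\mathcal{R}=\Qb[x_1^{\pm1},\ldots,x_n^{\pm1},1/Q]\otimes_{\Qb[t]}\Qb(t).$$
Then $\Spec\mathcal{R}$ is a smooth affine variety of dimension $n-1$ over $\Qb(t)$. Let $H$ be its de Rham cohomology in degree $n-1$, which is finite-dimensional. To $R\in\mathcal{R}$ we attach the class $[R]$ of $R\,\frac{dx_2}{x_2}\wedge\cdots\wedge\frac{dx_n}{x_n}$. This gives
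$$H=\mathcal{R}\Big/\sum_{i=2}^n(x_i\partial_{x_i}-x_1\partial_{x_1})\mathcal{R},$$
and the Gauss--Manin connection \cite{KO} makes $t\,d/dt$ act by $[R]\mapsto[x_1\partial_{x_1}R]$. For all $i$ we have $\Delta(x_i\partial_{x_i}R)=t\frac{d}{dt}\Delta(R)$. Hence, as in \cite{Ch1}, $\Delta$ induces a $\Qb(t)$-linear map
\begin{equation}\label{eq:horizontal}
\Delta:H\longrightarrow\Qb((t))
\end{equation}
which commutes with $d/dt$.

\begin{Definition}\label{def:W}
Let $h=(\ell+3)^n$, and let $w_1,\ldots,w_h$ be the series $\Delta(x^m/Q)$ for $m\in\{-1,0,\ldots,\ell+1\}^n$. By (\ref{eq:horizontal}) they are annihilated by a common operator $L\in\Qb[t][d/dt]$ of some order $r\geqslant1$. We fix such an $L$ whose leading coefficient is a monic polynomial. Let $\Sigma\subset\mathbb{P}^1(\Qb)$ consist of $0$, $\infty$ and the roots of that polynomial.
\end{Definition}

We need one result from Hodge theory.

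\begin{Proposition}[Deligne]\label{prop:Deligne}
Let $F$ be a finite extension of $\mathbb{C}(t)$. Every one-dimensional subquotient of the differential module $H\otimes_{\Qb(t)}F$ has a trivial tensor power of positive order.
\end{Proposition}

\begin{proof}
Let $S$ be a sufficiently small smooth affine curve with function field $F$. Then $\Spec(\mathcal{R}\otimes F)$ extends to the complement of a relative simple normal crossings divisor in a smooth projective $S$-scheme, and the subquotient extends to $S$. The Gauss--Manin connection is regular (\cite{D1}, II, Th\'eor\`eme 7.9), so it suffices to show that the subquotient has finite monodromy. By the weight spectral sequence, its local system is a subquotient of some $R^ig_\ast\mathbb{C}$, where $g$ is a smooth projective morphism to $S$. By \cite{D2}, 4.2.6 and 4.2.8, $R^ig_\ast\mathbb{C}$ is semisimple, and its local subsystems of rank one have finite monodromy.
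\end{proof}

\subsection{A compactification}

Let $U\subset\mathbb{G}_m^n$ be the open set on which $Q\neq0$ and $t\notin\Sigma$. By resolution of singularities, we can choose a smooth projective variety $X\supset U$ over $\Qb$ such that $D=X-U$ is a simple normal crossings divisor and $t$ extends to a morphism $X\to\mathbb{P}^1$. For $s\in\Sigma$, the fibre $X_s$ is supported on $D$.

For a prime divisor $E$ on a smooth variety, and a rational form $\omega$ of top degree, we put
$$\nu_E(\omega)=\ord_E(\omega)+1.$$
If $Z=\sum z_EE$ is a divisor supported on $D$, the global sections of $\Omega^n_X(\log D)(-Z)$ are the $n$-forms which are regular on $U$ and satisfy $\nu_E\geqslant z_E$ for all components $E$ of $D$. They can be written $R\dlog x$ with $R\in\mathcal{R}$. We fix an integer $a_0\geqslant0$ such that
\begin{equation}\label{eq:a0}
\nu_E(\Omega)\geqslant-a_0\quad\text{for all components $E$ of $D$.}
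\end{equation}

These data have a model over a ring of the form $\mathcal{O}_F[1/N]$, with $F$ a number field. So for $p$ large we obtain a smooth projective variety $X_k$ over $k$ with a simple normal crossings divisor, whose components we still denote by $E$. The orders $\ord_E(u_s)$, for $s\in\Sigma$, and the inequalities (\ref{eq:a0}) are preserved. By generic base change, for a given $Z$ and for $p$ large, the sections of $\Omega^n(\log D)(-Z)$ on $X_k$ are spanned by the reductions of a given basis of the sections on $X$. We also take $p$ large enough that $\Sigma$ maps bijectively onto its reduction $\bar\Sigma\subset\mathbb{P}^1(k)$.

\subsection{Review on the Cartier operator}

On a smooth irreducible variety over $k$, the Cartier operator $\Car$ is an additive endomorphism of the space of rational forms of top degree (\cite{K1}, \S7; \cite{BK}, \S1.3). It satisfies $\Car(g^p\omega)=g\,\Car(\omega)$. In any formal coordinates $y$ at a point, it is given on Laurent series by
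\begin{equation}\label{eq:Cartier}
\Car\Big(\sum_m c_my^m\dlog y\Big)=\sum_m c_{pm}^{1/p}\,y^m\dlog y.
\end{equation}
Applying (\ref{eq:Cartier}) at a general point of a prime divisor $E$, we get
\begin{equation}\label{eq:order}
\nu_E(\Car\omega)\geqslant\nu_E(\omega)/p.
\end{equation}
In particular, $\Car$ preserves regularity along $E$. Applying (\ref{eq:Cartier}) at the origins of $\mathbb{A}^n$ and $\mathbb{A}^1$, we get
\begin{equation}\label{eq:commute}
\Car^i\Big(g\bar f\,\frac{dt}{t}\Big)=\Delta\big(\Car^i(g\bar\Omega)\big)\qquad(g\in k[t,1/t],\ i\geqslant0).
\end{equation}
The next lemma is the usual argument for algebraicity modulo $p$; compare \cite{CKMR} and \cite{AB}.

\begin{Lemma}\label{lem:span}
Let $p$ be large, and let $W$ be the $k$-span of $\bar w_1,\ldots,\bar w_h$.

(i) Let $q=p^i$, and let $g\in k[t,1/t]$ have exponents in $[-q,q]$. Then $\Car^i(g\bar f\,dt/t)\in W\,dt/t$.

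(ii) The series $\bar f$ is algebraic and separable over $k(t)$, and its conjugates span an $\mathbb{F}_p$-vector space of dimension at most $h$. In particular, $G_\pp$ embeds in $\GL_h(\mathbb{F}_p)$.
\end{Lemma}

\begin{proof}
(i) We have $\Car^i(g\bar\Omega)=\bar Q^{-1}\Car^i(g\bar P\bar Q^{q-1}\dlog x)$. The exponents of $g\bar P\bar Q^{q-1}$ in each variable lie in $[-q,(\ell+1)q]$. We conclude by (\ref{eq:Cartier}) and (\ref{eq:commute}).

(ii) We have $\bar f=\sum_{a=0}^{q-1}t^af_a^q$, where $f_a\,dt/t=\Car^i(t^{-a}\bar f\,dt/t)$, and $f_a\in W$ by (i). Taking $i=h-j$, we see that $\bar f^{p^j}$ lies in the $k(t)$-span of $\bar w_1^{p^h},\ldots,\bar w_h^{p^h}$ for $0\leqslant j\leqslant h$. These $h+1$ powers of $\bar f$ are therefore linearly dependent over $k(t)$. So $\bar f$ and its conjugates are roots of a non-zero additive polynomial of degree at most $p^h$. Finally, $\bar f$ is separable because $k((t))$ is a separable extension of $k(t)$.
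\end{proof}

\section{Around the exponents of diagonals}

This section takes place in characteristic zero. We compute the exponents of certain lattices in $H$ (\S3.1), and we deduce scalar differential equations which can be reduced modulo $p$ (\S3.2).

\subsection{Lattices attached to a singular fibre}

Let $s\in\Sigma$, $u=u_s$ and $\theta=\theta_s$. Let $O$ be the local ring of $\mathbb{P}^1_{\Qb}$ at $s$, and let $X_O=X\times_{\mathbb{P}^1}\Spec O$. We write $X_s=\sum m_EE$.

Let $\mathcal{A}^\bullet$ be the restriction of $\Omega^\bullet_X(\log D)$ to $X_O$. The section $du/u$ of $\mathcal{A}^1$ has residue $m_E\neq0$ along each component $E$ of $X_s$. So it does not vanish at any point of $X_s$ and, by properness, it does not vanish at any point of $X_O$. Hence the terms of the relative complex $\mathcal{K}^\bullet=\mathcal{A}^\bullet/\frac{du}{u}\wedge\mathcal{A}^{\bullet-1}$ are locally free. For every divisor $Z=\sum z_EE$ supported on $X_s$, there is an exact sequence
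\begin{equation}\label{eq:ses}
0\longrightarrow\mathcal{K}^{\bullet-1}(-Z)\xrightarrow{\ \frac{du}{u}\wedge\ }\mathcal{A}^\bullet(-Z)\longrightarrow\mathcal{K}^\bullet(-Z)\longrightarrow0.
\end{equation}
The hypercohomology group $\mathbb{H}^{n-1}(X_O,\mathcal{K}^\bullet(-Z))$ is a finitely generated $O$-module. After inverting $u$ it becomes $H$, and the connecting homomorphism of (\ref{eq:ses}) becomes the action of $\theta$ through the Gauss--Manin connection. Let $\Lambda(Z)$ be its image in $H$. It is stable under $\theta$, it spans $H$, and $\Lambda(Z+X_s)=u\Lambda(Z)$.

The following is a version of Katz's computation of exponents \cite{K2}. We include the proof because we need the twist by $Z$, and because $D$ may have horizontal components.

\begin{Proposition}\label{prop:lattice}
We have $b_Z(\theta)\Lambda(Z)\subset u\Lambda(Z)$, where
$$b_Z(T)=\prod_{E\subset X_s}\ \prod_{j=0}^{m_E-1}\Big(T-\frac{z_E+j}{m_E}\Big).$$
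\end{Proposition}

\begin{proof}
One passes from $Z$ to $Z+X_s$ by adding one component at a time. So it suffices to prove that, for every $Z$ and every component $E$ of $X_s$,
\begin{equation}\label{eq:step}
\Big(\theta-\frac{z_E}{m_E}\Big)\Lambda(Z)\subset\Lambda(Z+E).
\end{equation}
Consider the quotient of (\ref{eq:ses}) by the same sequence for $Z+E$. It is a short exact sequence of complexes on $E$, with middle term $\mathcal{B}^\bullet=\mathcal{A}^\bullet(-Z)/\mathcal{A}^\bullet(-Z-E)$. By the naturality of connecting homomorphisms, (\ref{eq:step}) follows if the connecting homomorphism of this quotient sequence is multiplication by $z_E/m_E$.

Take local coordinates adapted to $D$, in which $E$ is given by $y=0$. The restriction of $y\partial_y$ to $E$, as a section of the logarithmic tangent bundle, does not depend on the coordinates. Contraction with it defines a global operator $\iota$ of degree $-1$ on $\mathcal{B}^\bullet$, with $\iota^2=0$. The contraction of $du/u$ is $m_E$. The Lie derivative along $y\partial_y$ acts on $\mathcal{B}^\bullet$ as multiplication by $z_E$, so that $d\iota+\iota d=z_E$.

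Every local section $\beta$ of $\mathcal{B}^\bullet$ decomposes as
$$\beta=\frac1{m_E}\,\iota\Big(\frac{du}{u}\wedge\beta\Big)+\frac1{m_E}\,\frac{du}{u}\wedge\iota\beta.$$
Thus $\ker\iota$ splits the quotient sequence in each degree. If $\iota\beta=0$, then $\iota d\beta=z_E\beta$, so the second component of $d\beta$ is $\frac{z_E}{m_E}\frac{du}{u}\wedge\beta$. This computes the connecting homomorphism and proves (\ref{eq:step}).
\end{proof}

\subsection{Local differential equations}

\begin{Proposition}\label{prop:local}
Let $s\in\Sigma$ and $R_1,\ldots,R_m\in\mathcal{R}$. Write $u=u_s$ and $\theta=\theta_s$.

(i) There are a monic polynomial $B$, all of whose roots are rational, and an operator $A\in\Qb[u][\theta]$, such that
\begin{equation}\label{eq:local}
\big(B(\theta)-uA\big)\,\Delta(R_j)^{[s]}=0\qquad(1\leqslant j\leqslant m).
\end{equation}

(ii) Let $\alpha\in\mathbb{Q}$, and let $Z$ be a divisor supported on $X_s$ such that $z_E>\alpha m_E$ for all components $E$ of $X_s$. If all the forms $R_j\dlog x$ are sections of $\mathcal{A}^n(-Z)$ on $X_O$, then $B$ can be chosen with all its roots greater than $\alpha$.
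\end{Proposition}

\begin{proof}
We have
$$R_j\dlog x=\frac{du}{u}\wedge R_j^{[s]}\,\frac{dx_2}{x_2}\wedge\cdots\wedge\frac{dx_n}{x_n}.$$
So, in case (ii), the classes $[R_j^{[s]}]$ come from sections of the top term $\mathcal{K}^{n-1}(-Z)$, and they lie in $\Lambda(Z)$. In case (i), they lie in $\Lambda(Z)$ if we take for $Z$ a sufficiently negative multiple of $X_s$.

Let $N$ be the direct sum of $m$ copies of $\Delta(\Lambda(Z))$. It is a finitely generated $O$-module, stable under $\theta$, and it contains $g=(\Delta(R_j)^{[s]})_j$. By Proposition \ref{prop:lattice}, we have $b_Z(\theta)N\subset uN$. Let $N_0=O[\theta]g\subset N$. By the Artin--Rees lemma, there is $l\geqslant1$ such that $N_0\cap u^lN\subset uN_0$. Put
$$B(T)=b_Z(T)\,b_Z(T-1)\cdots b_Z(T-l+1).$$
Since $b_Z(\theta-j)u^j=u^jb_Z(\theta)$, we have $B(\theta)g\in N_0\cap u^lN$. Hence $B(\theta)g=uA_0g$ for some $A_0\in O[\theta]$.

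Multiply this equation by a common denominator $1+uc(u)$ of the coefficients of $A_0$, and move $uc(u)B(\theta)g$ to the right-hand side. This gives (\ref{eq:local}). The roots of $B$ are rational and at least $\min_E z_E/m_E$, which proves both assertions.
\end{proof}

We will use (\ref{eq:local}) as follows. For $p$ large, the reduced operator annihilates every $k$-linear combination $g$ of the reductions of the series $\Delta(R_j)^{[s]}$. Suppose that $g$ belongs to a finite separable extension of $k(t)$. Since $d/dt$ extends uniquely to that field, the equation holds in each of its completions. If $g$ has an expansion $cu^\lambda+\cdots\in k((u^{1/e}))$ at a place above $\bar s$, with $c\neq0$ and $p\nmid e$, then the coefficient of $u^\lambda$ in the equation gives
\begin{equation}\label{eq:indicial}
B(\lambda)\equiv0\pmod p.
\end{equation}

\begin{Definition}\label{def:kappa}
For each $s\in\Sigma$, let $B_s$ be a polynomial given by Proposition \ref{prop:local} (i) for the functions $x^m/Q$ of Definition \ref{def:W}. Let $\mathcal{E}\subset\mathbb{Q}$ be the finite set consisting of $1,\ldots,r$ and the roots of all the $B_s$. Write the elements of $\mathcal{E}$ as fractions $a/b$ in lowest terms, with $b>0$. Let $\kappa$ be the maximum of the numbers $|a|+b$, and let $e_0$ be the least common multiple of the denominators $b$.
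\end{Definition}

\section{Around ramification and poles modulo $p$}

We isolate the terms of a Puiseux expansion of $\bar f$ (\S4.1). For the primes at which the conclusion of Theorem 2 fails, we then bound the ramification (\S4.2) and the poles (\S4.3). We write $K=k(t,\bar f)$.

\subsection{Isolating a term of a Puiseux expansion}

\begin{Definition}
We call $\pp$ \emph{exceptional} if the order of $G_\pp$ is prime to $p$ and every place of $K$ has ramification index less than $p/\kappa$ over $k(t)$.
\end{Definition}

Let $\pp$ be exceptional. Let $v$ be a place of $K$ above a point $s\in\mathbb{P}^1(k)$, with ramification index $e$, and let $u=u_s$. Since $e<p$, the completion of $K$ at $v$ is $k((u^{1/e}))$. We write
\begin{equation}\label{eq:expansion}
\bar f\,\frac{dt}{t}=\sum_{\lambda\in\frac1e\mathbb{Z}}c_\lambda u^\lambda\,\frac{du}{u},
\end{equation}
and we say that $\lambda$ \emph{occurs at} $v$ if $c_\lambda\neq0$.

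\begin{Lemma}\label{lem:isolate}
Suppose that $\lambda$ occurs at $v$. For every sufficiently large power $q=p^i$, there is an integer $a$ with $0\leqslant a<q$ such that:

(i) the number $\alpha=(\lambda+a)/q$ belongs to $\frac1e\mathbb{Z}\cap[0,1]$;

(ii) $\Car^i(u^a\bar f\,dt/t)=w\,dt/t$, where $w\in W\cap K$, and the leading exponent of $w^{[s]}$ at $v$ is $\alpha$.
\end{Lemma}

\begin{proof}
Since $e$ is prime to $p$, there is a unique $a\in[0,q)$ such that $q$ divides the integer $e\lambda+ea$. Then $\alpha\in\frac1e\mathbb{Z}$. If $q>e|\lambda|$, we have $-1/e<\alpha<1+1/e$, which gives (i).

The function $w$ lies in $K$ because $\Car$ acts on the rational forms of the curve of $K$. It lies in $W$ by Lemma \ref{lem:span} (i). Apply (\ref{eq:Cartier}) with the coordinate $u^{1/e}$, noting that $e^{1/p}=e$ in $k$. We obtain
$$w^{[s]}=\sum_{j\in\mathbb{Z}}c_{\lambda+jq/e}^{1/q}\ u^{\alpha+j/e}.$$
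The exponents in (\ref{eq:expansion}) are bounded below, so the terms with $j<0$ vanish when $q$ is large.
\end{proof}

The size of $q$ in this lemma may depend on $\pp$. This does not matter, since the bounds on $\alpha$ and the space $W$ do not depend on $q$.

\subsection{The ramification}

\begin{Proposition}\label{prop:ramification}
Let $\pp$ be exceptional, with $p$ large.

(i) If $s\notin\bar\Sigma$, then $v$ is unramified and $\bar f$ has no pole at $v$.

(ii) If $s\in\bar\Sigma$, then $e$ divides $e_0$.
\end{Proposition}

\begin{proof}
Let $\lambda$ occur at $v$, and let $q$, $a$, $\alpha$ and $w$ be as in Lemma \ref{lem:isolate}.

If $s\in\bar\Sigma$, then (\ref{eq:indicial}) shows that $\alpha\equiv\rho\pmod p$ for some $\rho\in\mathcal{E}$.

If $s\notin\bar\Sigma$, then $w$ has leading exponent $\alpha-1$ at $v$, and the leading coefficient of $\bar L$ does not vanish at $s$. The coefficient of $u^{\alpha-1-r}$ in the equation $\bar Lw=0$ gives
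$$(\alpha-1)(\alpha-2)\cdots(\alpha-r)\equiv0\pmod p.$$
So $\alpha\equiv\rho\pmod p$ for some $\rho\in\{1,\ldots,r\}\subset\mathcal{E}$.

In both cases, write $\rho=a'/b'$ in lowest terms. The integer $b'e\alpha-a'e$ is divisible by $p$. Its absolute value is at most $e(b'+|a'|)\leqslant e\kappa<p$. Hence it is zero, and $\alpha=\rho$.

If $s\notin\bar\Sigma$, this forces $\alpha=1$, so $\lambda=q-a$ is a positive integer. Thus $\bar f^{[s]}\in u\,k[[u]]$, that is, $\bar f\in k[[u]]$. If $s\in\bar\Sigma$, we get $\lambda=q\rho-a\in\frac1{e_0}\mathbb{Z}$. The assertions on $e$ follow, since the completion of $K$ at $v$ is generated over $k((u))$ by $\bar f^{[s]}$.
\end{proof}

\subsection{The poles}

\begin{Proposition}\label{prop:poles}
Let $\pp$ be exceptional, with $p$ large. If $\lambda$ occurs at a place above $\bar\Sigma$, then $\lambda\geqslant-a_0$.
\end{Proposition}

\begin{proof}
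(a) We first make some choices in characteristic zero. Let $s\in\Sigma$ and $\alpha\in\frac1{e_0}\mathbb{Z}\cap[0,1]$; there are finitely many such pairs. For every component $E$ of $D$, put $m_E=\ord_E(u_s)$. This integer is positive exactly when $E\subset X_s$. Define
$$Z_{s,\alpha}=\sum_{m_E>0}\big(\lfloor\alpha m_E\rfloor+1\big)E+\sum_{m_E<0}m_EE.$$
The second sum is supported on another fibre and does not meet $X_O$. So Proposition \ref{prop:local} (ii) applies to a basis of the global sections of $\Omega_X^n(\log D)(-Z_{s,\alpha})$. It gives an equation (\ref{eq:local}) whose polynomial $B_{s,\alpha}$ has all its roots greater than $\alpha$. In particular, $B_{s,\alpha}(\alpha)$ is a non-zero rational number.

We take $p$ large enough that all these numbers are $p$-adic units, and that the base change property of \S2.3 holds for all the divisors $Z_{s,\alpha}$.

(b) Suppose that some $\lambda<-a_0$ occurs at a place $v$ above $\bar s$, where $s\in\Sigma$. Apply Lemma \ref{lem:isolate} with $q=p^i>a_0$. By Proposition \ref{prop:ramification}, the resulting number $\alpha$ lies in $\frac1{e_0}\mathbb{Z}\cap[0,1]$. The form $\Omega'=\Car^i(u^a\bar\Omega)$ is regular on $U_k$. By (\ref{eq:a0}) and (\ref{eq:order}), it satisfies
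$$\nu_E(\Omega')\geqslant\frac{am_E-a_0}{q}$$
for every component $E$ of $D$.

If $m_E\leqslant0$, the right-hand side is greater than $m_E-1$, so $\nu_E(\Omega')\geqslant m_E$. If $m_E>0$, then
$$\nu_E(\Omega')\geqslant\frac{a-a_0}{q}\,m_E>\frac{a+\lambda}{q}\,m_E=\alpha m_E.$$
Therefore $\Omega'$ is a section of $\Omega^n(\log D)(-Z_{s,\alpha})$ on $X_k$. It is thus a $k$-linear combination of the reductions of the basis chosen in (a).

By (\ref{eq:commute}) we have $\Delta(\Omega')=w\,dt/t$, and $w^{[\bar s]}$ has leading exponent $\alpha$ at $v$. Now (\ref{eq:indicial}) gives $B_{s,\alpha}(\alpha)\equiv0\pmod p$, which contradicts the choice of $p$.
\end{proof}

\section{The return to characteristic zero}

We write $\bar f$ as a sum of solutions of first order equations of bounded complexity (\S5.1). We deduce Theorems 1 and 2 (\S5.2), and we give consequences and examples (\S5.3).

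\subsection{A decomposition of bounded complexity}

We use Jordan's theorem in the following form, which is a special case of \cite{LP}, Theorem 0.2. There is an integer $J$, depending only on $h$, such that every subgroup of $\GL_h(\mathbb{F}_p)$ of order prime to $p$ has an abelian normal subgroup of index at most $J$. We put
$$a_1=a_0+1,\qquad J'=(a_1+1)\,|\Sigma|\,J.$$

\begin{Proposition}\label{prop:decomposition}
Let $\pp$ be exceptional, with $p$ large. For $1\leqslant j\leqslant h$, there are series $g_j\in t^{-a_1}k[[t^{1/e_0}]]$ and $y_j\in k[[t^{1/e_0}]]$, and non-zero polynomials $\Phi_j\in k[T,Y]$ of degree at most $J'$ in each variable, such that
\begin{equation}\label{eq:decomposition}
\bar f=g_1+\cdots+g_h,\qquad t\,\frac{dg_j}{dt}=y_jg_j,\qquad\Phi_j(t,y_j)=0.
\end{equation}
\end{Proposition}

\begin{proof}
Let $\widetilde K$ be the Galois closure of $K$ over $k(t)$. Its completions are composita of completions of $K$. So, by Proposition \ref{prop:ramification}, it is unramified outside $\bar\Sigma$, and the inclusion $K\subset k((t))$ extends to an embedding $\widetilde K\subset k((t^{1/e_0}))$.

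We normalize the valuations above a point $s$ so that $u_s$ has valuation $1$. By Propositions \ref{prop:ramification} and \ref{prop:poles}, every conjugate of $\bar f$ has valuation at least $-a_1$ at the places above $\bar\Sigma$, and has no other pole. The same holds for every $k$-linear combination $g$ of these conjugates. A non-zero such $g$ has at most $a_1|\Sigma||G_\pp|$ poles on the curve of $\widetilde K$, counted with multiplicity, and hence at most that many zeros.

By Lemma \ref{lem:span} (ii) and Jordan's theorem, $G_\pp$ has an abelian subgroup $\Gamma$ of index at most $J$. Let $K'$ be its fixed field. The $k$-span of the conjugates of $\bar f$ has dimension at most $h$. The action of $\Gamma$ on it is diagonalizable, because $|\Gamma|$ is prime to $p$. So $\bar f=g_1+\cdots+g_h$, where each $g_j$ lies in this span and is either zero or an eigenvector of $\Gamma$. If $g_j=0$, we take $y_j=0$ and $\Phi_j=Y$.

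Otherwise, $y_j=tg_j^{-1}dg_j/dt$ is invariant under $\Gamma$, so it lies in $K'$. It has no pole above $0$ or $\infty$; in particular, $y_j\in k[[t^{1/e_0}]]$. We count its poles on the curve of $K'$.

At the places above $\bar\Sigma$, it has valuation at least $-1$. These places contribute at most $|\Sigma|J$ poles. Elsewhere its poles are simple, and lie under zeros of $g_j$. Since $\widetilde K$ is unramified there, these zeros form free orbits under $\Gamma$. They therefore contribute at most $a_1|\Sigma||G_\pp|/|\Gamma|\leqslant a_1|\Sigma|J$ poles.

Hence either $y_j$ is constant, or $[K':k(y_j)]\leqslant J'$. We also have $[K':k(t)]\leqslant J\leqslant J'$. In both cases, the irreducible polynomial relating $t$ and $y_j$ has degree at most $J'$ in each variable.
\end{proof}

\subsection{Proof of the theorems}

\begin{Proposition}\label{prop:algebraic}
If there are exceptional $\pp$ with arbitrarily large residue characteristic, then $f$ is algebraic.
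\end{Proposition}

\begin{proof}
(a) Choose a sequence of exceptional ideals whose residue characteristics tend to infinity, and a non-principal ultrafilter on the set of indices. Let $k^\ast$ be the ultraproduct of the residue fields. Reduction defines an embedding $\Qb\to k^\ast$.

Take the classes in $k^\ast$ of the coefficients of the series and polynomials of Proposition \ref{prop:decomposition}. The integers $h$, $a_1$, $e_0$ and $J'$ do not depend on $\pp$. So we obtain series $g_j\in t^{-a_1}k^\ast[[t^{1/e_0}]]$ and $y_j\in k^\ast[[t^{1/e_0}]]$, and polynomials $\Phi_j\in k^\ast[T,Y]$. These polynomials are non-zero, because only finitely many monomials are available.

Each coefficient of an identity in (\ref{eq:decomposition}) is a fixed polynomial relation between finitely many coefficients of the data. Hence (\ref{eq:decomposition}) holds over $k^\ast$, with $f$ in place of $\bar f$. All the coefficients lie in a countable extension of $\Qb$, which we embed in $\mathbb{C}$ over $\Qb$.

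(b) The field $F=\mathbb{C}(t,y_1,\ldots,y_h)\subset\mathbb{C}((t^{1/e_0}))$ is a finite extension of $\mathbb{C}(t)$. The space $\sum_jFg_j$ is a sum of differential $F$-modules of dimension at most one, and it contains $f$. By semisimplicity, the differential submodule $M$ generated by $f$ is a direct sum of one-dimensional submodules $Fz$.

On the other hand, $M$ is contained in the image of the horizontal map $H\otimes_{\Qb(t)}F\to\mathbb{C}((t^{1/e_0}))$ induced by (\ref{eq:horizontal}). So each $Fz$ is a subquotient of $H\otimes_{\Qb(t)}F$. By Proposition \ref{prop:Deligne}, there are $m\geqslant1$ and $b\in F^\times$ such that $mz'/z=b'/b$. Then $z^m/b$ is a constant, so $z$ is algebraic over $F$.

Hence $f$ is algebraic over $\mathbb{C}(t)$. Since its coefficients lie in $\Qb$, it is algebraic over $\Qb(t)$.
\end{proof}

\begin{proof}[Proof of Theorem 2]
The first assertion is the contrapositive of Proposition \ref{prop:algebraic}. If $p$ divides $|G_\pp|$, then $G_\pp$ has an element of order $p$. Otherwise the inertia subgroups of $G_\pp$ are cyclic, and one of them has order at least $p/\kappa$.
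\end{proof}

\begin{proof}[Proof of Theorem 1]
(i) The group $G_\pp$ embeds in the symmetric group on $d_\pp(f)$ letters, and every ramification index of $K$ is at most $d_\pp(f)$. So both cases of Theorem 2 give $d_\pp(f)\geqslant p/\kappa$.

(ii) Let $\Phi\in\Qb[T,Y]$ be irreducible, with $\Phi(t,f)=0$. By the Bertini--Noether theorem, for $p$ large, $\bar\Phi$ is irreducible over $k$ and has the same degree in $Y$.
\end{proof}

\subsection{Consequences and optimality}

\begin{Corollary}
Let $(a_m)$ be a sequence of integers whose generating series is a diagonal, for example a multiple binomial sum in the sense of \cite{BLS}. If $(a_m)$ is eventually periodic modulo infinitely many primes, then it satisfies a linear recurrence with constant coefficients.
\end{Corollary}

\begin{proof}
For these primes, the generating series has a rational reduction. By Theorem 1 (i) it is algebraic, and by Theorem 1 (ii) it has degree one.
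\end{proof}

The next statement applies to every $f=\sum a_mt^m\in1+t\mathbb{Z}[[t]]$ which is a transcendental diagonal and satisfies the Lucas congruences $a_{mp+j}\equiv a_ma_j\pmod p$ for $0\leqslant j<p$. Indeed, these congruences say that $\bar f=\big(\sum_{j<p}\bar a_jt^j\big)\bar f^{\,p}$.

\begin{Corollary}
Let $f$ be a transcendental diagonal. If $p$ is large and $\bar f^{\,p-1}\in k(t)$, then $G_\pp$ is a subgroup of $\mathbb{F}_p^\times$ of index less than $\kappa$.
\end{Corollary}

\begin{proof}
By Kummer theory, $G_\pp$ is a subgroup of $\mathbb{F}_p^\times$. By Theorem 2, its order is at least $p/\kappa$.
\end{proof}

\begin{Remark}\label{rem:optimal}
The series
$$f_0=\sum_{m\geqslant0}\binom{2m}{m}^2t^m=\Delta\Big(\frac1{(1-x_1-x_2)(1-x_3-x_4)}\Big)$$
has a logarithmic singularity at $t=1/16$, so it is transcendental. It satisfies the Lucas congruences for all $p$, so $d_\pp(f_0)\leqslant p-1$. The order of growth in Theorem 1 is therefore optimal.

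Diagonals form a ring (see \cite{AB}). So, for $j\geqslant1$, the power $f_0^j$ is also a transcendental diagonal, and $d_\pp(f_0^j)\leqslant(p-1)/j$ when $p\equiv1\pmod j$. Thus the constant $c$ must depend on $f$.
\end{Remark}

\end{document}
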